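\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=20mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}

\title{First order PDEs without differentially algebraic solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Jouanolou's theorem for scalar first order PDEs in $n\ge2$ independent variables. Take a very general hypersurface in a rational homogeneous contact manifold, in a class exceeding that of the contact line bundle by an ample class. Then no local holomorphic solution of the corresponding PDE satisfies an algebraic differential equation, of any order, other than the consequences of the PDE. In particular, no solution is differentially algebraic, and the radical differential ideal of the equation is maximal. The solution set in a differentially closed field is strongly minimal. The statement about holomorphic solutions also holds for the Hamilton--Jacobi equation of a very general polynomial Hamiltonian of degree at least four, at every energy, and so applies to its KAM tori.
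\end{abstract}

\maketitle

\noindent\textbf{Keywords:} first order PDEs, adjoint variety, characteristic foliation, differential transcendence, Hamilton--Jacobi equation, strong minimality

\medskip\noindent\textbf{MSC 2020:} 12H05, 35F20, 32M25, 53D10, 70H20, 03C60

\section{Introduction}

\subsection{Starting point}
Exact solutions of a PDE are usually found by imposing a second equation compatible with the first. Symmetry reduction, separation of variables and the method of Lagrange and Charpit all work in this way. If the PDE is algebraic, one wants the second equation to be algebraic too, and it is natural to ask whether this can be done for a typical PDE. That is: \emph{does a very general polynomial PDE have even one solution satisfying an additional algebraic differential equation?} For a first order ODE this is the question of algebraic solutions, which Jouanolou answered in the negative \cite{Jou}. With several independent variables the additional equation may have arbitrarily high order, so that infinitely many jet spaces have to be controlled at once. We answer the question for scalar equations of first order, in the families described below.

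\subsection{Context}
The closest earlier work is due to Bernstein and Lunts \cite{BL} and to Lunts \cite{Lun}. They show that the cone defined by a very general form of degree at least four on a symplectic vector space contains no smaller involutive cone, and they use this to construct maximal left ideals in Weyl algebras. For a nonlinear PDE, their theorem excludes additional equations of \emph{first} order, and in particular algebraic solutions. Jouanolou's theorem was extended to foliations by curves on projective manifolds by Coutinho and Pereira \cite{CP}.

Related questions come from model theory. Poizat expected a general nonlinear ODE to be strongly minimal, and results of this kind were proved by DeVilbiss and Freitag \cite{DF} and by Jaoui \cite{Jao}. For PDEs, Kowalski \cite{Kow} has shown that distinct generic solutions of the inviscid Burgers equation are independent. That equation, however, has many solutions which are not generic. He also reports joint work with Freitag and Le\'on S\'anchez on strongly minimal PDEs, whose basic example has a differentially transcendental coefficient. Our equations have polynomial coefficients, and our statements concern all of their solutions.

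\subsection{Generic solutions of a first order PDE}\label{ss:generic}
Let $F(x,u,p)$ be an irreducible polynomial on $\C^{2n+1}$ with $F_{p_n}\neq0$. A \emph{solution} is a holomorphic function $u$ on some connected open subset of $\C^n$ with $F(x,u,\nabla u)=0$. Throughout the paper we write
$$m=n-1,\qquad t=x_n,\qquad y=(x_1,\dots,x_m),\qquad q=(p_1,\dots,p_m).$$
The equation makes every derivative of $u$ involving $t$ algebraic over the remaining ones, provided $F_{p_n}$ does not vanish on $u$. The following is therefore the strongest transcendence property a solution can have.

\begin{definition}
A solution $u$ is \emph{generic} if the functions $x_1,\dots,x_n$ and $\partial_y^\sigma u$, $\sigma\in\mathbb{N}^m$, are algebraically independent over $\C$.
\end{definition}

A function is \emph{differentially algebraic} if its derivatives of all orders generate a field of finite transcendence degree. Examples are the elementary, Liouvillian, holonomic and abelian functions, the solutions of algebraic ODEs, and compositions of these. For $n\ge2$ a generic solution is not differentially algebraic.

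\subsection{A first look at the results}
As in Jouanolou's theorem, the degree of an equation is measured on a compactification. We use the rational homogeneous contact manifolds, each of which contains $\C^{2n+1}$ as an open cell. The simplest one gives the following statement. If $\Phi$ is a polynomial of degree $d\ge3$ whose coefficients are algebraically independent over $\Q$, then every solution of
$$\Phi(x,\nabla u,\,2u-x\cdot\nabla u)=0$$
is generic. We obtain the same conclusion for Hamilton--Jacobi equations $H(x,\nabla u)=E$. The method depends on Cauchy characteristics, and we make no claim about equations of higher order.

\subsection{Plan of the paper}
Section \ref{sec:main} states the results and describes the methods. Section \ref{sec:pre} contains the necessary facts about contact vector fields, coordinates and frames. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and the remaining results in Section \ref{sec:further}. Section \ref{sec:explicit} gives explicit equations.

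\section{Description of main results and methods}\label{sec:main}

\subsection{Basic constructions and results}
Let $\g$ be a complex simple Lie algebra, $G$ the corresponding simply connected group, and $X\subset\PP\g$ the closed orbit, called the \emph{adjoint variety}. It has odd dimension $2n+1$ and carries an invariant contact distribution $\CC$. The line bundle $L=TX/\CC$ is ample, and $H^0(X,L)\simeq\g$. In type $\mathsf C$ we have $X=\PP^{2n+1}$ and $L=\OO(2)$. In type $\mathsf A$ we have $X=\PP T^*\PP^{n+1}$ and $L=\OO(1,1)$. In all other types $L$ generates the Picard group.

The open cell of $X$ has Darboux coordinates $(x,u,p)$, which we fix in Lemma \ref{lem:coord}. A line bundle $A$ on $X$ is trivial on this cell, and the trivialisation is unique up to a constant. Hence $H^0(X,A)$ is identified with a space $\Pol_A$ of polynomials $F(x,u,p)$, that is, of first order PDEs. As usual, \emph{very general} means outside a countable union of proper Zariski closed subsets.

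\begin{theorem}\label{thm:main}
Let $n\ge2$ and assume that $A\otimes L^{-1}$ is ample. Then every solution of a very general equation $F\in\Pol_A$ is generic. The families concerned are as follows.
\begin{center}\fbox{\begin{tabular}{l|l|l|l}
\normalfont type & $A$ & \normalfont restriction & \normalfont equation\\ \hline
$\mathsf C$ & $\OO(d)$ & $d\ge3$ & $\Phi(x,p,2u-x\cdot p)=0$, \ $\deg\Phi\le d$\\
$\mathsf A$ & $\OO(a,b)$ & $a,b\ge2$ & $\Phi(x,u;\,p,u-x\cdot p)=0$, \ $\deg\Phi\le(a,b)$\\
\normalfont other & $L^{d}$ & $d\ge2$ & \normalfont a form of degree $d$ on $\g$, restricted to $X$
\end{tabular}}\end{center}
\end{theorem}

\begin{remark}
The restrictions on $d$ are sharp. A general element of $\Pol_L\simeq\g$ is a general conjugate of an element of a Cartan subalgebra. By \eqref{eq:cartan} below, the latter has the solution $u=0$, so the former has an algebraic solution. The same holds for $\OO(1)$ in type $\mathsf C$, where every nonzero section is conjugate to $p_1$. We do not treat the bidegrees $(a,1)$ and $(1,b)$ in type $\mathsf A$.
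\end{remark}

\subsection{Additional results}
Equations that do not involve $u$ are not very general in the above sense, and they have their own statement.

\begin{theorem}\label{thm:HJ}
Let $n\ge2$ and let $H(x,p)$ be a very general polynomial of degree $d$ on $\C^{2n}$. If $d\ge4$, then for every $E\in\C$ every solution of $H(x,\nabla u)=E$ is generic. If $d=3$, the same holds for all but countably many $E$.
\end{theorem}

Both theorems have a purely algebraic form. Let $\C(x)\{u\}$ be the ring of differential polynomials in $u$.

\begin{corollary}\label{cor:max}
Let $F$ be as in Theorem \ref{thm:main}, or $F=H-E$ as in Theorem \ref{thm:HJ}. Then the radical of the differential ideal generated by $F$ is a maximal differential ideal of $\C(x)\{u\}$.
\end{corollary}

One may even allow the additional equation to have arbitrary coefficients, at the price of finitely many exceptions.

\begin{theorem}\label{thm:sm}
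Under the hypotheses of Theorem \ref{thm:main}, let $F$ be very general and let $\mathcal S$ be its set of zeros in a differentially closed field $\mathcal U\supset\C(x)$ with $n$ commuting derivations. Then a differential polynomial over $\mathcal U$ either vanishes on $\mathcal S$ or has finitely many zeros in $\mathcal S$. Thus $\mathcal S$ is strongly minimal, although each of its elements generates a differential field of infinite transcendence degree.
\end{theorem}

\subsection{Methods}
The proof has two parts. The first shows that the characteristic foliation has no proper invariant subvariety of positive dimension. Here we follow the pattern of \cite{BL,Lun,CP}: such a subvariety would contain a singular point, and then a separatrix. The second part passes from first order to all orders. We lift the characteristic flow to bundles of transverse frames and show that the lifts have no rational first integrals. In the language of Malgrange \cite{Mal}, the transverse Galois groupoid is as large as possible; compare Casale's computation for the first Painlev\'e equation \cite{Cas}. The tools for this part are a specialisation principle in the spirit of Ziglin \cite{Zig} and of Casale and Davy \cite{CD}, and Poincar\'e's method of expanding a first integral in a small parameter. We prove the versions that we need.

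\section{Prerequisites}\label{sec:pre}

\subsection{Contact vector fields and characteristics}
Put $\theta=du-\sum p_i\,dx_i$. A function $F(x,u,p)$ defines the vector field
$$V_F=\sum F_{p_i}\partial_{x_i}-\sum(F_{x_i}+p_iF_u)\partial_{p_i}+\Big(\sum p_iF_{p_i}-F\Big)\partial_u .$$
It satisfies $\theta(V_F)=-F$ and $\mathcal L_{V_F}\theta=-F_u\theta$, and every contact vector field is of this form. We have $[V_f,V_g]=V_{[f,g]}$, where
$$[f,g]=V_f(g)+f_u\,g .$$
The field $V_F$ is tangent to $\E=\{F=0\}$ and to the $1$-graph $\{(x,u(x),\nabla u(x))\}$ of every solution. Its integral curves on $\E$ are the \emph{characteristics}. Up to a nonvanishing factor, $V_F|_\E$ is independent of the Darboux chart and of the local equation of $\E$. On a smooth $\E$ it vanishes exactly where $T\E=\CC$, and we call such points \emph{singular}.

A closed subvariety is \emph{invariant} under a vector field if its ideal is stable. The components and the singular locus of an invariant subvariety are invariant.

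We use the same notation on $Y=\C^{2m+1}$, with coordinates $(y,u,q)$ and contact form $\vartheta=du-\sum q_i\,dy_i$. The functions $\eta=\sum a_iy_iq_i-bu$ generate a diagonal torus acting on $Y$:
\begin{equation}\label{eq:torus}
V_\eta=\sum a_iy_i\partial_{y_i}+\sum(b-a_i)q_i\partial_{q_i}+bu\,\partial_u,\qquad [\eta,g]=V_\eta(g)-bg .
\end{equation}
We say that $g$ has \emph{weight} $\chi$ if $[\eta,g]=\chi(\eta)g$ for all such $\eta$. Finally, we call
\begin{equation}\label{eq:h}
h=\sum_{i=1}^m\alpha_iy_iq_i-\beta u
\end{equation}
\emph{regular} if the numbers $\beta$, $\alpha_i$, $\beta-\alpha_i$ and $\beta-2\alpha_i$ are all nonzero.

\begin{lemma}\label{lem:gen}
Let $m\ge1$.
\begin{enumerate}
\item The functions $y_i$, $q_i$, $y_iy_j$, $q_iq_j$, $y_1^3$ generate the Lie algebra $\C[y,q]$.
\item If $h$ is regular, the functions $y_i$, $q_i$, $y_ih$, $q_ih$ generate the Lie algebra $\C[y,u,q]$.
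\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $[q_1,y_1]=1$, and $[q_i^2,y_iy_j]$ is a nonzero multiple of $q_iy_j$. So we obtain all polynomials of degree at most $2$. The quadratic forms make up $\mathfrak{sp}_{2m}$, which acts irreducibly on the forms of each degree. It remains to note that $[y_1^2q_1,y_1^e]=e\,y_1^{e+1}$.

(2) If $f$ does not involve $u$, then $[f,\cdot]$ is a derivation. Hence \eqref{eq:torus} gives
$$[y_i,y_jh]=(\beta-\alpha_i)y_iy_j,\qquad [q_i,q_jh]=\alpha_iq_iq_j,\qquad [y_1^2,y_1h]=(\beta-2\alpha_1)y_1^3 .$$
By (1) the algebra contains $\C[y,q]$. Since it contains $y_1h$ and $\beta\ne0$, it contains $uy_1$. For $g\in\C[y,q]$, the bracket $[uy_1,u^jg]$ equals $-u^{j+1}g_{q_1}$ plus terms of lower degree in $u$. The claim follows by induction on this degree.
\end{proof}

\subsection{Darboux coordinates on the adjoint variety}
The coordinates below are the Darboux coordinates attached to a Lagrangian splitting of $\g_{-1}$, as in \cite[Section 6]{AGMM}. We need to know some polynomials lying in $\Pol_A$.

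\begin{lemma}\label{lem:coord}
Let $n\ge1$. There are coordinates $(x,u,p)$ on the open cell of $X$ with $\CC=\ker\theta$, and a regular function $h$, with the following property. If $A\otimes L^{-1}$ is ample, then $\Pol_A$ contains $u$, all polynomials of degree at most $2$ in $(x,p)$, and all products $x_ih$ and $p_ih$.
\end{lemma}

\begin{proof}
In type $\mathsf C$, use the affine chart $[1:x:p:w]$ with contact form $dw+x\cdot dp-p\cdot dx$, and set $w=2u-x\cdot p$. In type $\mathsf A$, let $(x,u)$ be a point of $\C^{n+1}$ and $p$ the slope of a hyperplane through it. The spaces $\Pol_A$ are then those in the table of Theorem \ref{thm:main}, and any regular $h$ will do.

In the other types, let $\g=\g_{-2}\oplus\dots\oplus\g_2$ be the grading defined by the highest root $\beta$. The roots of $\g_1$ come in pairs $\alpha_i$, $\beta-\alpha_i$, with $1\le i\le n$. The Heisenberg group $N=\exp(\g_{-2}\oplus\g_{-1})$ acts simply transitively on the open cell, and $\g_{-1}$ gives the contact plane at the origin $o$. The Heisenberg algebra spanned by $V_1,V_{x_i},V_{p_i}$ acts in the same way on $\C^{2n+1}$. Matching these fields with root vectors identifies the two contact manifolds. An element of the Cartan subalgebra vanishes at $o$, so it is determined by its brackets with the Heisenberg algebra. It is therefore the contact vector field of
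\begin{equation}\label{eq:cartan}
\sum_{i=1}^n\alpha_ix_ip_i-\beta u ,
\end{equation}
where the roots are evaluated on that element. Thus $\Pol_L$ contains $1$, $x_i$, $p_i$ and the functions \eqref{eq:cartan}. Since $A=L^d$ with $d\ge2$, the space $\Pol_A$ contains all products of two of them.

Let $h$ be a general function \eqref{eq:cartan} with $\alpha_n=0$. For $i<n$, the positive roots $\beta$, $\alpha_i$, $\beta-\alpha_i$ are not proportional to $\alpha_n$. Neither is the nonzero form $\beta-2\alpha_i$, because it vanishes on the grading element and $\alpha_n$ does not. So $h$ is regular.
\end{proof}

\subsection{Transverse frames}\label{ss:frames}
Let $n\ge2$. We treat two settings together. In the \emph{contact} setting $F$ is any polynomial, and a local biholomorphism of $Y$ is \emph{admissible} if it preserves $\ker\vartheta$. In the \emph{strict} setting $F$ does not involve $u$, and an admissible map has to preserve $\vartheta$ itself.

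For $k\ge1$, let $\Fr_k\to Y$ be the bundle of $k$-jets at $0$ of admissible maps. Its structure group $G_k$ consists of the jets fixing $0$, and is a connected linear algebraic group. Heisenberg translations give $\Fr_k\simeq Y\times G_k$. Admissible maps act on $\Fr_k$ by composition on the left, so their vector fields $V_f$ lift to fields $V_f^{(k)}$. The lifts commute with $G_k$ and respect brackets. They span every tangent space of $\Fr_k$ when $f$ runs through $\C[y,u,q]$, or through $\C[y,q]$ in the strict setting.

Put $\E'=\{F=0,\ F_{p_n}\ne0\}\subset\C^{2n+1}$. This variety is \'etale over $\C\times Y$, so locally it has the form $p_n+K(t,y,u,q)=0$. On it,
$$\xi:=V_F/F_{p_n}=\partial_t+V_K .$$
The flow of $\xi$ carries the slices $t=\mathrm{const}$ to one another by admissible maps. It therefore lifts to the smooth affine variety
$$R_k=R_k(F)=\E'\times_Y\Fr_k,\qquad\text{with generator}\qquad \xi_k=\partial_t+V_K^{(k)} .$$
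The coefficients of $\xi_k$ are obtained from the derivatives of $K$. Hence they are regular on $R_k$ and depend algebraically on $F$.

In the contact setting put $B=\E'$ and $\Gamma=G_k$. In the strict setting let $B\subset\C^{2n}$ be the quotient of $\E'$ by the translations in $u$, and put $\Gamma=\C\times G_k$. In both settings $R_k\to B$ is a principal $\Gamma$-bundle, and $\xi_k$ is $\Gamma$-invariant.

\begin{definition}
We call $F$ \emph{transitive} if $\E'$ is nonempty and irreducible and no $\xi_k$ has a nonconstant rational first integral.
\end{definition}

\begin{lemma}\label{lem:dense}
Let $F$ be transitive.
\begin{enumerate}
\item A closed $\xi_k$-invariant subvariety $W\subset R_k$ which dominates $B$ is equal to $R_k$.
\item A solution is generic as soon as the part of its $1$-graph lying in $\E'$ has Zariski dense image in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
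(1) Suppose $W\ne R_k$. The functions $(\rho,\gamma)\mapsto f(\rho\gamma)$, with $f$ vanishing on $W$, generate a nonzero ideal $J\subset\C(R_k)\otimes\C[\Gamma]$. It is stable under $\xi_k\otimes1$. Choose a nonzero element $\sum a_i\otimes e_i$ of $J$ with the fewest terms, and normalise it so that $a_1=1$. Its derivative is shorter, hence zero. So the $a_i$ are first integrals, and therefore constants. Thus $J$ contains a nonzero $e\in\C[\Gamma]$.

Clearing denominators, we find a nonzero $b\in\C[R_k]$ such that $b(\rho)e(\gamma)=0$ whenever $\rho\gamma\in W$. Since $W$ dominates $B$, some $w\in W$ lies in a fibre on which $b$ is not identically zero. Then $b(w\gamma^{-1})e(\gamma)=0$ for all $\gamma$. This contradicts the irreducibility of $\Gamma$.

(2) Let $\Lambda$ be the $1$-graph of $u$, and $\Lambda_t\subset Y$ the $1$-graph of $u(\cdot,t)$. Call a point of $R_k$ over $\Lambda$ \emph{adapted} if it is the jet of an admissible map sending the zero section $\{u=q=0\}$ to $\Lambda_t$. For any function $f$, the map
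\begin{equation}\label{eq:shear}
(y,u,q)\longmapsto\big(y+y_0,\ u+f(y+y_0),\ q+\nabla f(y+y_0)\big)
\end{equation}
preserves $\vartheta$ and sends the zero section to the $1$-graph of $f$. So there are adapted points over every point of $\Lambda\cap\E'$. Since $\xi$ is tangent to $\Lambda$, the local flow of $\xi_k$ preserves them. By (1) they are Zariski dense in $R_k$.

A general frame sends the zero section to the $1$-graph of a function, and it determines the $k$-jet of that function. This defines a rational map $R_k\dashrightarrow\C\times J^k(\C^m,\C)$, which is dominant by \eqref{eq:shear}. At an adapted point the map is regular, with value $(t,y,\partial_y^\sigma u)_{|\sigma|\le k}$. These values are therefore Zariski dense, for every $k$.
\end{proof}

\subsection{Specialisation of first integrals}
Fix a finite dimensional space $\Pol$ of polynomials and an embedding of each $G_k$ in an affine space. Let $\Sigma_{k,D}\subset\Pol$ be the set of irreducible $F$ with $F_{p_n}\ne0$ for which there are polynomials $P,Q$ of degree at most $D$, linearly independent on $R_k(F)$, with $Q\,\xi_kP=P\,\xi_kQ$ on $R_k(F)$. This set is constructible by Chevalley's theorem. An irreducible $F$ with $F_{p_n}\ne0$ is transitive exactly when it lies in no $\Sigma_{k,D}$.

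\begin{lemma}\label{lem:spec}
Let $c\mapsto F_c$ be a morphism from a smooth irreducible curve $C$ to $\Pol$, with $F_c\in\Sigma_{k,D}$ for general $c$. Let $c_0\in C$ be a point at which $\E'$ is nonempty and irreducible. After a finite base change, the total space $\mathcal R$ of the family $R_k(F_c)$ has a rational first integral of $\xi_k$ whose restriction to $R_k(F_{c_0})$ is defined and nonconstant.

In particular, a transitive polynomial does not lie in the closure of $\Sigma_{k,D}$.
\end{lemma}

\begin{proof}
After a finite base change we may choose $P$ and $Q$ with coefficients in $\C(C)$. The variety $\mathcal R$ is smooth over $C$ with irreducible general fibre, so it is smooth and irreducible. The function $P/Q$ is nonconstant on the general fibre. Hence $\mathcal N=\C(C)(P/Q)$ is a field of first integrals of transcendence degree $2$.

Consider the valuation of $\C(\mathcal R)$ along the divisor $R_k(F_{c_0})$. Its residue field has transcendence degree $\dim\mathcal R-1$ over $\C$. Over the residue field of $\mathcal N$, its transcendence degree is at most that of $\C(\mathcal R)$ over $\mathcal N$, which is $\dim\mathcal R-2$. So some element of $\mathcal N$ has a nonconstant residue. The last assertion follows by joining a point of the closure to $\Sigma_{k,D}$ by a curve.
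\end{proof}

\subsection{Two facts about linear equations}

\begin{lemma}\label{lem:ode}
Let $\Bbbk\supset\C$ be a field, $\nu\in\C\setminus\Z$, $\kappa\in\C$, $a\in\Bbbk$ and $j\in\Z$. Suppose that $c\in\Bbbk(t)$ satisfies
$$tc'+(\nu+\kappa t)c=at^j .$$
If $a=0$ or $\kappa\ne0$, then $c=0$ and $a=0$.
\end{lemma}

\begin{proof}
Suppose $c\ne0$. It has no finite pole other than $0$, so it is a Laurent polynomial. Let $i\le l$ be its extreme exponents. The left hand side has a nonzero coefficient at $t^i$, because $i+\nu\neq0$. Hence $a\ne0$. If $\kappa\ne0$, it also has a nonzero coefficient at $t^{l+1}$, which is impossible.
\end{proof}

A ring with a derivation is \emph{simple} if it has no stable ideals other than $0$ and itself. The next lemma is due to Shamsuddin \cite{Sha}.

\begin{lemma}\label{lem:sha}
Let $(\mathcal A,\delta)$ be a simple $\Q$-algebra. Extend $\delta$ to $\mathcal A[z]$ by $\delta z=az+b$, with $a,b\in\mathcal A$. If no $r\in\mathcal A$ satisfies $\delta r=ar+b$, then $\mathcal A[z]$ is simple.
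\end{lemma}

\begin{proof}
Let $e$ be the least degree occurring in a nonzero stable ideal. The coefficients of $z^e$ in its elements of degree at most $e$ form a nonzero stable ideal of $\mathcal A$. So the ideal contains some $P=z^e+cz^{e-1}+\cdots$. By minimality, $\delta P=eaP$. If $e>0$, the coefficient of $z^{e-1}$ shows that $r=-c/e$ solves the equation. Hence $e=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Reformulation}
In this section $A\otimes L^{-1}$ is ample, and $\E\subset X$ denotes the projective hypersurface defined by $F\in\Pol_A$. For general $F$ it is smooth and irreducible, and $F_{p_n}\ne0$. We shall prove two statements.

\begin{proposition}\label{pro:noinv}
Let $n\ge1$ and let $F\in\Pol_A$ be very general. Then $\E$ has no proper closed subvariety of positive dimension which is invariant under the characteristic field.
\end{proposition}

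\begin{proposition}\label{pro:trans}
Let $n\ge2$. A very general $F\in\Pol_A$ is transitive in the contact setting. A very general polynomial $F(x,p)$ of degree $d\ge3$ is transitive in the strict setting.
\end{proposition}

They imply Theorem \ref{thm:main}. Indeed, the Zariski closure of the $1$-graph of a solution is invariant and has positive dimension. By Proposition \ref{pro:noinv} it is all of $\E$. The solution is then generic by Proposition \ref{pro:trans} and Lemma \ref{lem:dense}.

\subsection{Strategy}
Each proposition is reduced to a computation with a perturbation of one model equation. Take $h$ from Lemma \ref{lem:coord}, with coefficients as in \eqref{eq:h}. Choose numbers $\lambda_i$ and $\mu$ such that $1,\lambda_1,\dots,\lambda_m,\mu$ are linearly independent over $\Q$. The model is
\begin{equation}\label{eq:model}
F_0=t\,p_n+h_0+t\,h,\qquad h_0=\sum_{i=1}^m\lambda_iy_iq_i-\mu u .
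\end{equation}
By Lemma \ref{lem:coord}, the space $\Pol_A$ contains $F_0$ and the perturbations used below in the contact setting. Each computation leads to equations of the kind excluded by Lemma \ref{lem:ode}.

We shall use the following observation twice. Let $\lambda_i$ and $\mu$ be any numbers linearly independent over $\Q$, and let $\nu_j$ run through the numbers $\lambda_i$ and $\mu-\lambda_i$. Comparing the coefficients of $\mu$ and then those of the $\lambda_i$ shows that, for integers $k_j\ge0$:
\begin{equation}\label{eq:nonres}
\begin{aligned}
&\textstyle\sum k_j\nu_j=\nu_l \ \text{ only if the sum consists of the single term $\nu_l$,}\\
&\textstyle\sum k_j\nu_j=\mu \ \text{ only if the sum is $\lambda_i+(\mu-\lambda_i)$ for some $i$.}
\end{aligned}
\end{equation}

\subsection{Proof of Proposition \ref{pro:noinv}}
The first step is Bott's vanishing argument \cite{Bot}.

\begin{lemma}\label{lem:bott}
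If $\E$ is smooth, every nonempty closed invariant subvariety $Z\subset\E$ contains a singular point.
\end{lemma}

\begin{proof}
Suppose not, and take $Z$ minimal. Then $Z$ is smooth and connected, of dimension $e\ge1$. Near a point of $Z$ we can solve $V_F(f)=F_uf$ with $f$ nowhere zero. The form $f\theta|_\E$ is then nowhere zero, annihilates $V_F$ and is invariant under it. Two such forms differ by a first integral. So $L^{-1}|_Z$ has local frames $s_a$ whose transition functions are constant along the characteristics.

Since $L$ is ample, there is a metric for which $\omega=i\partial\bar\partial\log\|s_a\|^2$ is a K\"ahler form on $Z$. The restrictions of the forms $\partial\log\|s_a\|^2$ to the characteristics agree on overlaps. Extend them to a smooth $(1,0)$-form $\tau$ on $Z$. Then $\partial\log\|s_a\|^2-\tau$ is a section of the conormal bundle of the foliation, which is holomorphic of rank $e-1$. It follows that
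$$\omega+i\bar\partial\tau=-i\bar\partial\big(\partial\log\|s_a\|^2-\tau\big)$$
has vanishing $e$-th power. Stokes' theorem now gives $\int_Z\omega^e=0$, a contradiction.
\end{proof}

We next study a singular point at the origin $o$. Let $\Pol^o\subset\Pol_A$ be the subspace defined by $F(o)=0$ and $d_oF|_{\CC_o}=0$. It has codimension $2n+1$. For $F\in\Pol^o$, put $\mu=-F_u(o)$ and let $Q(x,p)$ be the quadratic part of $F|_{u=0}$. The linear part $M_F$ of $V_F$ at $o$ preserves $\CC_o$ and acts by $\mu$ on the quotient. On $\CC_o$ it is
$$\dot x=Q_p,\qquad \dot p=-Q_x+\mu p .$$
By Lemma \ref{lem:coord}, both $Q$ and $\mu$ are arbitrary. So $M_F|_{\CC_o}$ runs through $\mathfrak{sp}_{2n}\oplus\C$. For very general $F\in\Pol^o$ we therefore have:
\begin{itemize}
\item[(i)] the eigenvalues on $\CC_o$ are $\lambda_i$ and $\mu-\lambda_i$ $(1\le i\le n)$, with $\lambda_1,\dots,\lambda_n,\mu$ linearly independent over $\Q$.
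\end{itemize}
Assume (i), and let $v\in\CC_o$ be an eigenvector with eigenvalue $\nu$. There is a unique formal curve $\gamma=vs+\gamma_2s^2+\cdots$ in $\C^{2n+1}$ with
$$\nu s\,\gamma'(s)=V_F(\gamma(s)).$$
Indeed, the equation expresses $(k\nu-M_F)\gamma_k$ through the earlier coefficients, and $k\nu$ is not an eigenvalue for $k\ge2$. We call $\gamma$ a \emph{separatrix}.

\begin{lemma}\label{lem:sep}
For very general $F\in\Pol^o$ we also have:
\begin{itemize}
\item[\normalfont(ii)] the $2n$ components $t,y,u,q$ of each separatrix are algebraically independent over $\C$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the variety of pairs $(F,[v])$, where $F\in\Pol^o$ and $v\in\CC_o$ is an eigenvector of $M_F$. For fixed $[v]$ this imposes $2n-1$ independent linear conditions on $F$. So $\mathcal T$ is a vector bundle over $\PP\CC_o$. It is irreducible, and $\dim\mathcal T=\dim\Pol^o$. No proper closed subset of $\mathcal T$ dominates $\Pol^o$, and hence it suffices to treat a very general point of $\mathcal T$.

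Normalise $v$ by $dt(v)=1$. The coefficients $\gamma_k$ are rational functions on $\mathcal T$, regular wherever (i) holds and the normalisation is possible. Linear independence of the monomials of bounded degree in $t,y,u,q$ is witnessed by a nonzero minor in their Taylor coefficients. It is therefore enough to find one pair for which the conclusion holds.

Take $F=F_0+t^2+t\sum(y_i+q_i)$, with $F_0$ as in \eqref{eq:model}. The derivation $\delta=V_F$ satisfies $\delta t=t$ and
\begin{align*}
\delta y_i&=(\lambda_i+\alpha_it)\,y_i+t,\\
\delta q_i&=\big(\mu-\lambda_i+(\beta-\alpha_i)t\big)\,q_i-t,\\
\delta u&=(\mu+\beta t)\,u-t\textstyle\sum y_i-t^2 .
\end{align*}
Condition (i) holds with $\lambda_n=1$. The separatrix of the eigenvalue $1$ has $t=s$. It gives a homomorphism $\C(t)[y,q,u]\to\C((t))$ whose kernel is a proper $\delta$-stable ideal. So it suffices to show that $\C(t)[y,q,u]$ is simple. We adjoin the variables one at a time and use Lemma \ref{lem:sha}.

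List the $y_i$ and $q_i$ as $z_1,\dots,z_{2m}$, so that $\delta z_l=(\nu_l+\kappa_lt)z_l\pm t$ with $\kappa_l\ne0$. Suppose that $r\in\C(t)[z_1,\dots,z_{l-1}]$ solves the equation of $z_l$. If $r$ has positive degree, then each term $c(t)z^k$ of top degree satisfies
$$tc'+\Big(\sum k_j\nu_j-\nu_l+\big(\sum k_j\kappa_j-\kappa_l\big)t\Big)c=0 .$$
By \eqref{eq:nonres}, the number $\sum k_j\nu_j-\nu_l$ is a nonzero integer combination of $\lambda_1,\dots,\lambda_m,\mu$. It is thus not an integer, and Lemma \ref{lem:ode} gives $c=0$. Hence $r\in\C(t)$, and $tr'-(\nu_l+\kappa_lt)r=\pm t$. This too contradicts Lemma \ref{lem:ode}.

Suppose finally that $r\in\C(t)[y,q]$ solves the equation of $u$. If $m=0$, then $tr'-(\mu+\beta t)r=-t^2$, contrary to Lemma \ref{lem:ode}. Let $m\ge1$. The same argument about terms of top degree, with the second line of \eqref{eq:nonres}, shows that
$$r=\sum c_iy_iq_i+\sum\big(f_i(t)y_i+g_i(t)q_i\big)+r_0(t),\qquad c_i\in\C .$$
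The coefficients of $q_1$ and of $y_1$ in the equation give
$$tg_1'-(\lambda_1+\alpha_1t)g_1=-c_1t,\qquad tf_1'-\big(\mu-\lambda_1+(\beta-\alpha_1)t\big)f_1=(c_1-1)t .$$
By Lemma \ref{lem:ode} the first forces $c_1=0$ and the second forces $c_1=1$. So there is no such $r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:noinv}]
Let $N\subset G$ be the Heisenberg group acting simply transitively on the open cell. Finitely many translates $gN\cdot o$ cover $X$, and $\dim N$ is the codimension of $\Pol^o$ in $\Pol_A$. Hence, for a proper closed subset $\mathcal B\subset\Pol^o$, the sets $gN\cdot\mathcal B$ are not dense in $\Pol_A$. It follows that each singular point of a very general $F\in\Pol_A$ can be moved to $o$ in such a way that (i) and (ii) hold.

Let $Z\subset\E$ be irreducible, invariant and of positive dimension. By Lemma \ref{lem:bott} we may assume that $o\in Z$ is such a point. The eigenvalues of $V_F|_\E$ at $o$ are nonresonant by \eqref{eq:nonres}. By Poincar\'e's formal linearisation theorem, there are formal coordinates on $\E$ in which $V_F=\sum\nu_jz_j\partial_{z_j}$.

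Let $T_o$ be the Zariski closure of this linear flow. It is a torus of rank $n+1$ containing the scalars, and its weights on the $z_j$ are distinct. The eigenspaces of $V_F$ in $\C[[z]]$ are the weight spaces of $T_o$, and each consists of forms of a single degree. The completed ideal of $Z$ is stable under $V_F$ and adically closed, so it contains the weight components of its elements. Thus it is generated by the ideal of a $T_o$-stable cone of positive dimension. By Borel's fixed point theorem this cone contains a coordinate axis. That axis is a separatrix, and (ii) gives $\dim Z\ge2n$. Hence $Z=\E$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:trans}}\label{ss:trans}
By Lemma \ref{lem:spec} it suffices to find one transitive polynomial in each family.

In the contact setting, let $F_0$ be as in \eqref{eq:model} and let $T$ be the torus \eqref{eq:torus}. Let $S$ be the set of generators in Lemma \ref{lem:gen}(2). Their weights are $a_i-b$, $-a_i$, $a_i$ and $b-a_i$.

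In the strict setting, replace both $h_0$ and $h$ in \eqref{eq:model} by $\sum\lambda_iy_iq_i$, and let $T$ be the subtorus $b=0$. Let $S$ be the set of generators in Lemma \ref{lem:gen}(1). Their weights are $\pm a_i$, $\pm(a_i+a_j)$ and $3a_1$.

In both settings the weights $\chi_g$ of the elements $g\in S$ are pairwise distinct, and $\chi_g(h)\ne0$. Moreover $\chi(h_0)\notin\Z$ for every nonzero character $\chi$ of $T$. Put
$$F_\varepsilon=F_0+\varepsilon\sum_{g\in S}g .$$
This polynomial lies in $\Pol_A$ in the contact setting. In the strict setting it is a cubic in $(x,p)$. The following lemma therefore completes the proof.

\begin{lemma}\label{lem:pencil}
$F_\varepsilon$ is transitive for all but countably many $\varepsilon$.
\end{lemma}

\begin{proof}
Each $F_\varepsilon$ is irreducible, with $R_k=\C^*\times\Fr_k$ and
$$t\,\xi_k=\Delta+\varepsilon\sum_{g\in S}V_g^{(k)},\qquad \Delta=t\partial_t+V_{h_0}^{(k)}+t\,V_h^{(k)} .$$
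If the lemma fails, some $\Sigma_{k,D}$ contains $F_\varepsilon$ for general $\varepsilon$. Apply Lemma \ref{lem:spec} at $\varepsilon=0$, and choose a formal parameter $s$ on the covering curve with $\varepsilon=s^r$. We obtain a first integral $\sum_{j\ge0}I_js^j$ with $I_j\in\C(R_k)$ and $I_0\notin\C$. The coefficients of $s^0$ and $s^r$ give
\begin{equation}\label{eq:two}
\Delta I_0=0,\qquad \Delta I_r=-\sum_{g\in S}V_g^{(k)}I_0 .
\end{equation}

Let $z$ stand for $(y,u)$ in the contact setting and for $y$ in the strict one. These coordinates transform by a basis of the characters of $T$. Hence $\C(\Fr_k)=\Bbbk(z)$ is purely transcendental over the field $\Bbbk$ of $T$-invariants. Expand the elements of $\C(R_k)$ as iterated Laurent series $\sum c_\chi(t)z^\chi$ with $c_\chi\in\Bbbk(t)$. The derivation $\Delta$ acts term by term:
$$c_\chi\longmapsto tc_\chi'+\big(\chi(h_0)+\chi(h)t\big)c_\chi .$$
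By Lemma \ref{lem:ode}, the first equation in \eqref{eq:two} forces $I_0\in\Bbbk$.

It follows that $V_g^{(k)}I_0$ is independent of $t$ and transforms by the character $\chi_g$. So it equals $a_gz^{\chi_g}$ with $a_g\in\Bbbk$. Since the $\chi_g$ are distinct, the coefficient $c$ of $z^{\chi_g}$ in $I_r$ satisfies
$$tc'+\big(\chi_g(h_0)+\chi_g(h)t\big)c=-a_g .$$
As $\chi_g(h)\ne0$, Lemma \ref{lem:ode} gives $a_g=0$.

Thus $I_0$ is annihilated by $V_g^{(k)}$ for all $g\in S$, and hence for all $g$ in the Lie algebra generated by $S$. By Lemma \ref{lem:gen} these fields span the tangent spaces of $\Fr_k$. So $I_0$ is constant, a contradiction.
\end{proof}

\section{Further discussion}\label{sec:further}

\subsection{Hamilton--Jacobi equations}
Here we work in the strict setting, and $\Pol$ is the space of polynomials of degree at most $d$ in $(x,p)$.

\begin{lemma}\label{lem:codim}
If $d\ge4$, every $\Sigma_{k,D}$ has codimension at least $2$ in $\Pol$.
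\end{lemma}

\begin{proof}
We first note that transitivity does not depend on the linear symplectic coordinates, among those in which $F_{p_n}\neq0$. Projecting along the characteristics and inverting the frame, we identify a point of $R_k$ with the $k$-jet of a submersion $\psi:(\E',z)\to(Y,0)$ such that $\psi^*\vartheta=\theta|_{\E'}$. Both directions of this identification are rational in the Taylor coefficients. The integral curves of $\xi_k$ are formed by the jets of a fixed $\psi$ along $\psi^{-1}(0)$. This description does not involve the coordinates. Moreover, every element of $\mathrm{Sp}_{2n}$ lifts to a polynomial automorphism of $\C^{2n+1}$ preserving $\theta$.

By Proposition \ref{pro:trans}, the set $\Sigma_{k,D}$ is not dense. Suppose that its closure has a component $\mathcal B$ of codimension $1$. Then $\mathcal B$ is stable under $\mathrm{Sp}_{2n}$ and under the scalars. Otherwise the translates of $\mathcal B\cap\Sigma_{k,D}$ would contain a dense open set of polynomials that are not transitive. Hence $\mathcal B$ is defined by a homogeneous $\mathrm{Sp}_{2n}$-invariant of positive degree.

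Take a transitive cubic $F_\varepsilon$ from Lemma \ref{lem:pencil}. The quartic $tF_\varepsilon$ tends to $0$ under the substitution $(t,p_n)\mapsto(st,s^{-1}p_n)$ as $s\to0$, so it lies in $\mathcal B$. But it has the same $\E'$ and $\xi$ as $F_\varepsilon$, so it is transitive. This contradicts Lemma \ref{lem:spec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HJ}]
The leading form $H_d$ is irreducible and involves $p_n$, so the same is true of every $H-E$. If $d\ge4$, Lemma \ref{lem:codim} shows that the line $\{H-E\}$ meets no $\Sigma_{k,D}$. If $d=3$, it meets each of them in a finite set, by Proposition \ref{pro:trans}. So $H-E$ is transitive for the stated values of $E$.

Let $u$ be a solution, and let $Z\subset\{H=E\}$ be the Zariski closure of the graph of $\nabla u$. The ideal of $Z$ is stable under the Hamiltonian field of $H$. The ideal of leading forms is therefore stable under the Hamiltonian field of $H_d$. On the cone $\{H_d=0\}$, the latter field projects to the characteristic field of the hypersurface $\{H_d=0\}\subset\PP^{2n-1}$. Hence the part of $Z$ at infinity is an invariant subvariety of that hypersurface, of dimension $\dim Z-1\ge n-1\ge1$.

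By Proposition \ref{pro:noinv}, applied to $\PP^{2n-1}$ and $\OO(d)$, it is the whole hypersurface. So $Z=\{H=E\}$, and $u$ is generic by Lemma \ref{lem:dense}.
\end{proof}

\subsection{Maximality}
We use Ritt's theorem of zeros: every proper differential ideal of $\C(x)\{u\}$ has a holomorphic zero on some open subset of $\C^n$ (see \cite{Ritt,Sei}).

\begin{proof}[Proof of Corollary \ref{cor:max}]
Let $[F]$ be the differential ideal generated by $F$, and let $\mathfrak p$ be its saturation by $F_{p_n}$. After multiplication by a power of $F_{p_n}$, any differential polynomial reduces modulo $[F]$ to a polynomial in $u_t$ and the $\partial_y^\sigma u$. Such a polynomial vanishes on a generic solution exactly when $F$ divides it. Hence $\mathfrak p$ is the ideal of every holomorphic solution. In particular, it is prime and does not contain $F_{p_n}$.

By Ritt's theorem, every proper differential ideal containing $F$ lies in $\mathfrak p$. So $\mathfrak p$ is a maximal differential ideal. A prime differential ideal containing $F$ cannot contain $F_{p_n}$, and hence equals $\mathfrak p$. The radical of $[F]$ is the intersection of these primes, so it is $\mathfrak p$.
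\end{proof}

\subsection{Relations between several solutions}
By Corollary \ref{cor:max}, every $u\in\mathcal S$ has the ideal $\mathfrak p$ over $\C(x)$. So it defines an embedding $\iota_u:\C(\E)\to\mathcal U$. Define its \emph{direction} to be the derivation
$$D_u=\sum_{i=1}^n\iota_u(F_{p_i}/F_{p_n})\,\partial_{x_i}$$
of $\mathcal U$. Differentiating the equation gives $D_u\circ\iota_u=\iota_u\circ\xi$. The first lemma adapts Kowalski's argument for the Burgers equation \cite{Kow}.

\begin{lemma}\label{lem:indep}
If $u_1,\dots,u_r\in\mathcal S$ have pairwise distinct directions, then all the $\partial_y^\sigma u_i$ are algebraically independent over $\C(x)$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the differential field generated by the $u_i$ over $\C(x)$. The K\"ahler differentials $\Omega_{\mathcal K/\C(x)}$ form a module over $\mathcal D=\mathcal K[\partial_{x_1},\dots,\partial_{x_n}]$. For fixed $i$, the differentials $d(\partial_y^\sigma u_i)$ are linearly independent. So they are a basis of $M_i=\mathcal D\,du_i$, and $M_i\simeq\mathcal D/\mathcal D\ell_i$, where $\ell_i$ is the linearisation of $F$ at $u_i$.

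The graded module of $M_i$ is the coordinate ring of the hyperplane $\Pi_i$ defined by the symbol of $D_{u_i}$. As this ring is a domain, every nonzero submodule of $M_i$ has characteristic variety $\Pi_i$. The characteristic variety of $\sum_{j\ne i}M_j$ lies in the union of the other $\Pi_j$. Hence the sum of the $M_i$ is direct, and all the $d(\partial_y^\sigma u_i)$ are linearly independent.
\end{proof}

\begin{lemma}\label{lem:finite}
Only finitely many elements of $\mathcal S$ have a given direction.
\end{lemma}

\begin{proof}
Let $\mathcal M\subset\C(\E)$ be the subfield generated by all $\xi^jx_i$ with $j\ge0$. The direction of $u$ determines $\iota_u$ on $\mathcal M$. So it suffices to show that $\C(\E)$ is algebraic over $\mathcal M$.

Suppose not. On a dense open subset of $\E'$, the differentials of the elements of $\mathcal M$ annihilate a nonzero $\xi$-invariant distribution $\mathcal W$. It is tangent to the slices $t=\mathrm{const}$ and lies in $\ker dy_1$. Choose a nonzero $v\in T_0Y$ which some frame sends into $\mathcal W$. The closure of the set of all such frames is a nonempty invariant subvariety of $R_1$. It dominates $\E$ by Proposition \ref{pro:noinv}, so it equals $R_1$ by Lemma \ref{lem:dense}.

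Thus every frame sends $v$ into $\ker dy_1$. But every nonzero $G_1$-stable subspace of $T_0Y$ contains the contact plane, and $dy_1$ vanishes on no contact plane. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sm}]
Since $\Pol_A$ contains $1$, $u$ and the $p_i$, Bertini's theorem shows that $F(x_0,\cdot,\cdot)$ is irreducible for general $x_0$. So $F$ is irreducible over $\mathcal U$.

Let $P$ be a differential polynomial over $\mathcal U$ with infinitely many zeros in $\mathcal S$. As $F_{p_n}$ has no zero in $\mathcal S$, we may assume that $P$ involves only $u_t$ and the $\partial_y^\sigma u$. Suppose that $F$ does not divide $P$. Eliminating $u_t$, we get a nonzero polynomial in the $\partial_y^\sigma u$ that vanishes at these zeros. Its coefficients generate a field of some finite transcendence degree $e$ over $\C(x)$.

By Lemma \ref{lem:finite}, some $e+1$ of the zeros have pairwise distinct directions. Adjoining the coefficients lowers the transcendence degree of their joint jet of high order by at least $e+1$, in view of Lemma \ref{lem:indep}. This is impossible. So $F$ divides $P$, and $P$ vanishes on $\mathcal S$.

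The set $\mathcal S$ is infinite, because its elements are not algebraic over $\C(x)$. Strong minimality now follows from quantifier elimination for differentially closed fields \cite{McG}.
\end{proof}

\section{Explicit PDEs}\label{sec:explicit}

\subsection{The cases $\mathsf C$ and $\mathsf A$}
By Ritt's theorem, all solutions of $F=0$ are generic exactly when $F$ and $P$ generate the unit differential ideal for every nonzero polynomial $P(x,\partial_y^\sigma u)$. This condition is preserved by the automorphisms of the field $\C$. These act transitively on the tuples of a given length that are algebraically independent over $\Q$, and a very general tuple is of this kind. Hence Theorem \ref{thm:main} applies to
$$\Phi(x,\nabla u,\,2u-x\cdot\nabla u)=0\qquad\text{and}\qquad \Phi(x,u;\,\nabla u,\,u-x\cdot\nabla u)=0,$$
in the stated degrees, whenever the full list of coefficients of $\Phi$ is algebraically independent over $\Q$. By the Lindemann--Weierstrass theorem one may take $e^{\sqrt2},e^{\sqrt3},e^{\sqrt5},\dots$, with a different prime for each monomial. The smallest example is a cubic in the five quantities $x_1$, $x_2$, $u_{x_1}$, $u_{x_2}$ and $2u-x_1u_{x_1}-x_2u_{x_2}$.

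\subsection{The Hamiltonian case}
The same choice of coefficients works in Theorem \ref{thm:HJ}. In particular, that theorem applies to Lebesgue almost every real polynomial Hamiltonian of degree $d\ge4$ with $n\ge2$ degrees of freedom. Where an analytic Lagrangian submanifold of an energy level is a graph over the $x$-space, its local generating functions solve the Hamilton--Jacobi equation. They are therefore not differentially algebraic. This covers every analytic Lagrangian KAM torus of such a Hamiltonian, and the stable and unstable manifolds of each of its hyperbolic equilibria.

\end{document}
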